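\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{lem}{Lemma}[section]
\newtheorem{defi}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}

\begin{document}

\title{Arnold Diffusion near Circular Coplanar Planetary Motions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this article, we prove that Arnold diffusion occurs in the spatial planetary problem arbitrarily close to circular coplanar motions, for any number $n\ge 2$ of planets. We first show that, at a mean motion resonance, true orbits shadow finite chains made of arcs of the hyperbolic slow manifold and of adiabatic excursions away from it. We then use these chains to steer the Laplace-Lagrange proper actions. At any resonance of order at least three between the two inner planets, and for almost all values of the other parameters, these actions can visit any finite sequence of values compatible with the conservation of the angular momentum and of the secular energy. The size of the drift is independent of the mass parameter $\mu$, and the time it takes is of order $1/\mu$.
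\end{abstract}

\maketitle

\section{Introduction}

\subsection{Secular systems and their integrals}
Perturbative celestial mechanics replaces Newton's equations by a secular system, obtained by averaging over the mean longitudes, and then by an integrable truncation of it. Two truncations are classical: the quadrupolar system of Harrington \cite{Harrington} and Lidov-Ziglin \cite{LZ}, for a small ratio of the semi major axes, and the Laplace-Lagrange system, for small eccentricities and inclinations. One then has to find out what the integrals of the truncation say about true motions. For the quadrupolar system near degenerate inner ellipses this question is treated by Zhao \cite{Zhao}, and it leads to the quasi-periodic almost-collision orbits of \cite{Zhao2}.

The integrals of the Laplace-Lagrange system are the \emph{proper actions}, the squared amplitudes of its normal modes. By the theorem of Arnold \cite{Arnold63}, completed by Robutel \cite{Robutel}, Herman and F\'ejoz \cite{Fejoz} and Chierchia-Pinzari \cite{CP}, they stay nearly constant forever on a set of positive measure. Away from mean motion resonances they are stable for long times, see \cite{CP2,Pinzari}. In the opposite direction, Arnold \cite{Arnold64} conjectured that the actions of such systems drift along suitable orbits, and named the three-body problem as an example. Herman \cite{Herman} asked for instability precisely in the domain of Arnold's theorem, that is, in any neighborhood of circular coplanar motions.

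The known constructions take place elsewhere. Restricted problems are treated in \cite{DKRS,FGKR,GKMR}. For the full planar three-body problem, Capi\'nski-Gidea \cite{CG} give a computer-assisted proof of diffusion near a chaotic restricted problem, and Guardia-Paradela \cite{GP} obtain local instability near parabolic motions. The results closest to ours are those of Clarke-F\'ejoz-Guardia \cite{CFG,CFG2}, who prove Arnold diffusion in the planetary problem with three widely separated planets, the inner two being highly inclined to each other. To our knowledge, no diffusion has been established for two planets on bounded orbits in the planetary limit, nor near circular coplanar motions for any number of planets.

\subsection{Diffusion of the proper actions}
Consider a Sun of mass $1$ and $n\ge2$ planets of masses $\mu m_1,\dots,\mu m_n$, with semi major axes near $a_1<\dots<a_n$. There are $d=2n-1$ proper actions $I=(I_1,\dots,I_d)$, with secular frequencies $\nu=(\nu_1,\dots,\nu_d)$; the definitions are recalled in Section \ref{S:prelim}. To leading order, $\sum I_j$ is the angular momentum deficit and $\nu\cdot I$ is the secular energy. We show that nothing else needs to be conserved.

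\begin{theo}\label{T:main}
Let $q_2>q_1\ge1$ be coprime integers with $k=q_2-q_1\ge3$, and let $a_2=(q_2/q_1)^{2/3}a_1$. For almost all $m_1,\dots,m_n>0$ and $a_3,\dots,a_n$ the following holds. Let $\eta>0$, and let $I^0,\dots,I^M\in\R^d_{\ge0}$ satisfy
$$\sum_j I^l_j=1,\qquad \nu\cdot I^l=\nu\cdot I^0\qquad(l=0,\dots,M).$$
There is $C>0$ such that, for every small enough $\rho>0$ and every $0<\mu<\mu_0(\rho)$, the spatial planetary problem has an orbit with vertical angular momentum, and times
$$0=t_0\le t_1\le\dots\le t_M\le\frac{C}{\mu\,\rho^{k-2}},$$
for which
$$|I(t_l)-\rho^2I^l|<\eta\rho^2\qquad(l=0,\dots,M).$$
On $[0,t_M]$ the semi major axes stay within $O(\sqrt\mu)$ of $a_1,\dots,a_n$, and the angular momentum deficit stays within $\eta\rho^2$ of $\rho^2$. When $n=2$, only countably many ratios $m_1/m_2$ are excluded.
\end{theo}

The eccentricities and inclinations of these orbits are $O(\rho)$, and the admissible ratios $a_2/a_1$ are dense. Therefore, for almost all $m_1,\dots,m_n$, \emph{every neighborhood of every circular coplanar prograde motion with distinct radii contains orbits along which the actions drift by an amount independent of $\mu$}. The drift is of the size of the actions themselves, and the time is optimal in both $\mu$ and $\rho$ (Remark \ref{R:time}).

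For two planets, for instance at the $5:2$ resonance, $\nu=(g_1,g_2,-g_1-g_2)$ with $g_1>g_2>0$, and the third mode is the mutual inclination. The theorem joins
$$I^0=(0,1,0)\qquad\text{to}\qquad I^1=\Bigl(\frac{g_1+2g_2}{2g_1+g_2},\,0,\,\frac{g_1-g_2}{2g_1+g_2}\Bigr).$$
A nearly coplanar system thus empties one eccentricity mode and becomes inclined. When $q_2/q_1$ is large, $I_2$ measures the angular momentum of the outer planet, which is the extra integral responsible for the integrability of the quadrupolar system. This integral is lost as well.

The theorem concerns finite times, and we do not estimate $\mu_0(\rho)$. It does not produce the wandering domains of Herman's question.

At the resonance the problem reduces to a pendulum whose amplitude is slowly modulated by the secular motion. That the resulting separatrix crossings generate chaos was discovered by Wisdom \cite{Wisdom} and analyzed by Neishtadt \cite{Neishtadt}; see \cite{BM} for two massive planets. The idea of creating a drift by switching between averaged systems is that of Gelfreich-Turaev \cite{GT} and Br\"annstr\"om-Gelfreich \cite{BG}. They assume that the frozen system has two hyperbolic periodic orbits with transversal connections, which a pendulum does not have. Orbits near the homoclinic set of a slowly varying system are constructed by Bolotin \cite{Bolotin}. Here we switch between waiting at the saddle and moving adiabatically, and we obtain the return to the saddle by counting oscillations and applying Wa\.zewski's principle \cite{Wazewski}.

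In Section \ref{S:prelim} we fix the notation and three non-degeneracy conditions, whose genericity is checked in Appendix \ref{A}. Chains are defined in Section \ref{S:chains} and shadowed in Section \ref{S:shadow}. In Section \ref{S:drift} we build chains along which the actions drift, and prove Theorem \ref{T:main}.

\section{Preliminaries on the Planetary Problem}\label{S:prelim}

We refer to \cite{Fejoz,CP,MD} for the classical facts of this section. Let $Q_j$ be the heliocentric position and $\mu P_j$ the barycentric momentum of the $j$-th planet. The Hamiltonian is $F=F_{Kep}+\mu F_{pert}$, with
$$F_{Kep}=\sum_j\Bigl(\frac{\|P_j\|^2}{2m_j}-\frac{m_j}{\|Q_j\|}\Bigr),\qquad F_{pert}=\frac12\Bigl\|\sum_jP_j\Bigr\|^2-\sum_{j<l}\frac{m_jm_l}{\|Q_j-Q_l\|}.$$
We use the Poincar\'e variables: $\Lambda_j=m_j\sqrt{a_j}$, the mean longitudes $\lambda_j$, and $z=(x,y)\in\C^{2n}$, where
$$x_j=\sqrt{\Lambda_j-G_j}\,e^{i\varpi_j},\qquad y_j=\sqrt{G_j-H_j}\,e^{i\Omega_j}.$$
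Here $G_j,H_j$ are the norm and the vertical component of the angular momentum of planet $j$, and $\varpi_j,\Omega_j$ are the longitudes of its pericenter and node. The Hamiltonian is analytic for $z$ in a small ball $B$, one has $F_{Kep}=-\sum m_j^3/2\Lambda_j^2$, and the equations of motion are
$$\dot\lambda=\partial_\Lambda F,\qquad\dot\Lambda=-\partial_\lambda F,\qquad\dot z=-i\partial_{\bar z}F.$$
The total angular momentum has components
$$C_1+iC_2=-i\sum_j\sqrt{2\Lambda_j}\,y_j+O(|z|^3),\qquad C_3=\sum_j\Lambda_j-|z|^2,$$
which do not depend on $\lambda$. The angular momentum deficit is $|z|^2$.

Let $\Lambda^*$ correspond to the fixed resonant values $a_j$, and set
$$\omega=(a_j^{-3/2})_j,\qquad q=(q_1,-q_2,0,\dots,0),\qquad\theta=q\cdot\lambda,$$
so that $q\cdot\omega=0$. Let $V(\theta,z)$ be the sum of the harmonics of $-F_{pert}(\Lambda^*,\lambda,z)$ which are multiples of $q$, and let $V_0(z)$ be its mean value. For a real function $f$ of $z$ we write $X_f=i\partial_{\bar z}f$. Note that $df(X_g)=-dg(X_f)$.

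The function $F_{pert}$ is invariant under $(\lambda_j,z)\mapsto(\lambda_j+t,e^{it}z)$, under $y\mapsto-y$, and under $(\lambda,z)\mapsto(-\lambda,\bar z)$. It follows that
\begin{equation}\label{E:V}
V(\theta,z)=V_0(z)+Re\{R(z)e^{i\theta}\}+O(|z|^{k+2}),
\end{equation}
where $R$ is a holomorphic homogeneous polynomial of degree $k$, even in $y$, with real coefficients. Real orthogonal changes of $x$ and of $y$ lead to the \emph{proper modes} $\zeta_0,\dots,\zeta_d$, in which
$$V_0=\text{const}+\sum_{j=1}^d\nu_j|\zeta_j|^2+O(|z|^4).$$
The mode $\zeta_0$, proportional to $\sum\sqrt{\Lambda_j^*}\,y_j$, is a tilt of the whole system and has zero frequency. The proper actions are $I_j=|\zeta_j|^2$, $1\le j\le d$. We put $\one=(1,\dots,1)\in\R^d$.

\begin{lem}\label{L:moment}
For each component $C_j$ of the angular momentum, evaluated at $\Lambda^*$, the function $dC_j(X_V)$ is the product of $\partial_\theta V$ by a function of $z$. The polynomial $R$ does not depend on $\zeta_0$.
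\end{lem}
\begin{proof}
As $C_j$ is independent of $\lambda$, the identity $\{C_j,F_{pert}\}=0$ holds harmonic by harmonic. It gives $dC_j(X_V)=-(q\cdot\partial_\Lambda C_j)\,\partial_\theta V$. For $C_1+iC_2$, the terms of degree $k-1$ in this identity read $\partial_{\zeta_0}R=0$.
\end{proof}

We shall work under the following conditions.
\begin{itemize}
\item[(H1)] The vector $(\omega_1,\omega_3,\dots,\omega_n)$ is Diophantine.
\item[(H2)] $\mathbf l\cdot\nu\neq0$ for every non-zero $\mathbf l\in\Z^d$ with $\mathbf l\cdot\one=0$.
\item[(H3)] If $b\in\R^d$ and $b\cdot\alpha$ is the same for all monomials $\zeta^\alpha$ occurring in $R$, then $b\in\R\one$.
\end{itemize}

\begin{prop}[Appendix \ref{A}]\label{P:generic}
Conditions {\rm(H1)--(H3)} hold for almost all $(m_1,\dots,m_n,a_3,\dots,a_n)$. If $n=2$, they hold for all but countably many ratios $m_1/m_2$.
\end{prop}

Near the origin, $\cC=\{z:C_1=C_2=0\}$ is a symplectic submanifold, and it is a graph over $(\zeta_1,\dots,\zeta_d)$ on which $\zeta_0=O(|z|^3)$. It is invariant under $X_{V_0}$ and under $z\mapsto e^{it}z$. Choose equivariant Darboux coordinates on $\cC$, tangent to $(\zeta_1,\dots,\zeta_d)$. The monomials $\zeta^\alpha\bar\zeta^\beta$ of $V_0|_\cC$ then satisfy $(\alpha-\beta)\cdot\one=0$, so by (H2) this function has a Birkhoff normal form of any order. We obtain analytic functions $\tilde I_j(\zeta_1,\dots,\zeta_d)$ such that
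\begin{equation}\label{E:Birkhoff}
\tilde I_j=I_j+O(|z|^3),\qquad d\tilde I_j(X_{V_0})=O(|z|^{k+1})\quad\text{on }\cC.
\end{equation}

\section{Averaging and Chains}\label{S:chains}

\subsection{The slow-fast system}
Let $\kappa=-F_{Kep}''(\Lambda^*)q\cdot q>0$ and $\eps=\sqrt{\mu/\kappa}$. We use the slow time $s=\mu t$ and the fast time $\tau=s/\eps$. From now on, dots and primes denote the derivatives with respect to $s$ and to $\tau$.

\begin{prop}\label{P:nf}
Fix $s_*>0$. For small $\mu$ there is a continuous family of orbits of $F$, parametrized by the initial values of variables $(\theta,p,z)$, along which
\begin{equation}\label{E:sf}
\theta'=\partial_p\cH+O(\eps^2),\qquad p'=-\partial_\theta\cH+O(\eps^2),\qquad z'=\eps X_V+O(\eps^2),
\end{equation}
as long as $s\le s_*$, $z\in B$ and $p$ stays in a given bounded set. Here
$$\cH=\tfrac12p^2+V(\theta,z)+\eps\,p\,V_1(\theta,p,z)$$
with $V_1$ analytic, $z$ differs from the Poincar\'e variable by $O(\eps^2)$, and $\Lambda=\Lambda^*+O(\eps)$.
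\end{prop}
\begin{proof}
Put $\Lambda=\Lambda^*+\sqrt\mu\,Y$. The motion is generated by $(F-F_{Kep}(\Lambda^*))/\sqrt\mu$ for the bracket $\{\,,\}_{Y,\lambda}+\sqrt\mu\,\{\,,\}_z$. This function expands as
$$\omega\cdot Y+\sqrt\mu\,\bigl(\tfrac12F_{Kep}''Y\cdot Y+F_{pert}(\Lambda^*,\lambda,z)\bigr)+O(\mu),$$
and the coefficient of $\mu$ vanishes at $Y=0$. By (H1), the equation $\omega\cdot\partial_\lambda\Psi=f$ has an analytic solution whenever $f$ is analytic and has no harmonic in $\Z q$. Three Lie transformations, with generators $\mu^{j/2}\Psi_j$, therefore give
$$\omega\cdot Y+\mu^{1/2}F_1+\mu F_2+\mu^{3/2}F_3+O(\mu^2),\qquad F_1=\tfrac12F_{Kep}''Y\cdot Y-V,$$
where the $F_j$ depend on $\lambda$ through $\theta$ only. Since $\Psi_1$ is independent of $Y$, the function $F_2$ still vanishes at $Y=0$.

Start with $Y$ parallel to $q$. The component of $Y$ orthogonal to $q$ moves with speed $O(\mu^2)$, so it remains $O(\mu)$ for $t\le s_*/\mu$. Write the parallel component as $-\kappa^{-1/2}p\,q$, and let $\cH$ be the restriction of $-F_1-\sqrt\mu F_2$ to this line. Hamilton's equations then become \eqref{E:sf}.
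\end{proof}

Since $dV(X_V)=0$, we have $\cH'=O(\eps^2)$. Thus $\cH$ varies by $O(\eps)$ for $s\le s_*$, and $p$ does stay bounded.

\subsection{Saddle arcs and excursions}
For frozen $z$, the function $p^2/2+V$ is the Hamiltonian of a pendulum. Let $W(z)=\max_\theta V$. Let $\cU$ be the open set where $V(\cdot,z)$ has exactly two critical points, both non-degenerate, and let $\theta_s(z)$ be its maximum point there. On $\cU$ we have $dW=d_zV|_{\theta=\theta_s}$, so that $X_V-X_W$ and $dW(X_V)$ are $O(|\theta-\theta_s|)$. Define
$$J(h,z)=\int_{V<h}\sqrt{2(h-V)}\,d\theta,\qquad S(z)=J(W(z),z).$$
The rate of change of the separatrix action $S$ along $X_W$ is, on $\cU$,
\begin{equation}\label{E:D}
D:=dS(X_W)=\int_\T\frac{dW(X_V)}{\sqrt{2(W-V)}}\,d\theta .
\end{equation}

Fix an energy $h$. The frozen pendulum rotates for $z\in\cD_+=\{W<h\}$ and librates for $z\in\cD_-=\{z\in\cU:\min V<h<W\}$. On these two sets we put
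$$[g]=\int_{V<h}\frac{g\,d\theta}{\sqrt{2(h-V)}},\qquad T=[1],\qquad\bar X=\frac{[X_V]}{T}.$$
Thus $T$ is the period of the rotation, or half the period of the libration. As $\bar X=-X_J/T$, the action $J(h,z)$ is a first integral of $\bar X$.

\begin{lem}\label{L:leave}
Let $z_0\in\cU$ with $W(z_0)=h$ and $D(z_0)\ne0$, and let $\sigma=-\operatorname{sign}D(z_0)$. Exactly one solution of $\dot z=\bar X$ in $\cD_\sigma$ tends to $z_0$ as $s\to0^+$, and it depends continuously on $z_0$. Every solution starting in $\cD_{-\sigma}$ near $z_0$ reaches $\{W=h\}$ within a time $O(|w\log|w||)$, where $w=h-W(z)$.
\end{lem}
\begin{proof}
In the integrals $[g]$, replace $h$ by $w+W(z)$ and regard $w$ and $z$ as independent. By the Morse lemma with parameters, $W-V=\psi^2/2$ near $\theta_s$, for a coordinate $\psi$ depending smoothly on $z$. Hence, for small $w\neq0$, the integrals $[g]$ and their $z$-derivatives are $O(|\log|w||)$. Moreover $[dW(X_V)]\to D$ as $w\to0$, by \eqref{E:D}. So $\dot w=-[dW(X_V)]/T$ has the sign $\sigma$, and we may take $w$ as the time:
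$$\frac{dz}{dw}=-\frac{[X_V]}{[dW(X_V)]},\qquad\frac{ds}{dw}=-\frac{T}{[dW(X_V)]}.$$
The right-hand sides are $O(|\log|w||)$, and they are Lipschitz in $z$ with constant $O(\log^2|w|)$. Both bounds are integrable at $w=0$. Picard's iteration and Gronwall's inequality give all the assertions.
\end{proof}

\begin{defi}
A \emph{saddle arc} is a non-trivial segment of an orbit of $X_W$ in $\cU\cap\{W=h\}$. An \emph{excursion} of sign $\sigma=\pm1$ is a solution of $\dot z=\bar X$ in $\cD_\sigma$ on a bounded interval $(s_-,s_+)$, which tends at its ends to points $z_\pm\in\cU\cap\{W=h\}$ with $\pm\sigma D(z_\pm)>0$. We associate to it the number
$$N(z_-)=\int_{s_-}^{s_+}\frac{ds}{T}.$$
\end{defi}

By Lemma \ref{L:leave}, excursions also issue from all points of $\{W=h\}$ near $z_-$. They depend continuously on that point, and so do their duration and $N$.

\begin{defi}
An excursion is \emph{twisted} if $N$ is not constant on any neighborhood of $z_-$ in the $X_W$-orbit of $z_-$. A \emph{chain} is a continuous path $z^*:[0,s_*]\to B$ which consists alternately of finitely many saddle arcs and twisted excursions, and which begins and ends with a saddle arc.
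\end{defi}

Since $[\partial_\theta V]=0$ and $\partial_\theta V(\theta_s,z)=0$, Lemma \ref{L:moment} shows that $C_1$, $C_2$ and $|z|^2$ are constant along any chain.

\section{Shadowing}\label{S:shadow}

\begin{theo}\label{T:shadow}
Let $z^*$ be a chain and $\eta>0$. For all small enough $\mu$, one of the orbits of Proposition \ref{P:nf} satisfies $|z(s)-z^*(s)|<\eta$ on $[0,s_*]$.
\end{theo}

This section contains the proof. The number $\eps$ is always assumed small enough, and all orbits considered have $\cH=h+O(\eps)$. Durations are measured in the time $\tau$ unless they are called slow. We set $\ell=\log^2\eps$.

\subsection{Passages near the saddle}
Let $K\subset\cU$ be a compact neighborhood of the saddle arcs of $z^*$. Choose $c>0$ and, for each excursion, compact neighborhoods $K_\pm\subset K$ of its ends on which $\pm\sigma D\ge3c$. For $z\in K$ put
$$\phi=\theta-\theta_s(z),\qquad w=\cH-W(z).$$
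By \eqref{E:sf},
\begin{equation}\label{E:local}
\begin{aligned}
w&=\tfrac12p^2-(W-V)+O(\eps|p|),&\qquad w'&=-\eps\,dW(X_V)+O(\eps^2),\\
\phi'&=p+O(\eps),&p'&=-\partial_\theta V+O(\eps).
\end{aligned}
\end{equation}
We call $\{|\phi|\le\delta\}$ the \emph{strip}; $\delta$ is a small constant, and $w_0\ll\delta^2$ is another one. In the strip, $W-V$ and $-\phi\,\partial_\theta V$ are comparable to $\phi^2$. If $|w|\le w_0$, then $|p|=O(\delta)$ in the strip and $|p|$ is comparable to $\delta$ on its two sides, which are therefore crossed transversally. A \emph{visit} is a maximal time interval spent in the strip, and a \emph{transit} is the interval between two visits. In this subsection we assume that $z\in K$ and $|w|\le w_0$.

\begin{lem}\label{L:visit}
On any part of a visit, of duration $L$,
$$\int|\phi|\,d\tau\le C(\delta+\eps L),\qquad\min|w|\le C(e^{-L/C}+\eps^2),$$
with $C$ independent of $\delta$.
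\end{lem}
\begin{proof}
We may assume that $L\ge1$ and that the interval is $[0,L]$. By \eqref{E:local}, the function $g=p\phi$ satisfies
$$g'\ge\frac{p^2+\phi^2}{C}-C\eps^2\ge\frac{|g|}{C}-C\eps^2.$$
Integrating from each end, where $g=O(\delta^2)$, we get
$$|g(\tau)|\le C\bigl(\delta^2e^{-\tau/C}+\delta^2e^{-(L-\tau)/C}+\eps^2\bigr).$$
By the first inequality, the integral of $p^2+\phi^2$ over a unit interval containing $\tau$ obeys a bound of the same form. The first estimate follows by the Cauchy-Schwarz inequality, and the second from $|w|\le C(p^2+\phi^2+\eps^2)$.
\end{proof}

We now choose $\delta$, and then $w_0$, so small that the following three properties hold.

\begin{itemize}
\item[(P1)] On a part of a visit of duration at most $\ell$, $w$ varies by at most $c\eps/10$. During a visit of duration at least $\ell/2$, $|w|\le c\eps/5$. During a visit of duration $O(1/\eps)$, $w$ varies by $O(\eps)$ and $z$ follows the flow of $X_W$ up to $O(\eps)$.
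\item[(P2)] A visit entered with $|w|=w_*\ge c\eps$ lasts at most $C|\log w_*|<\ell/2$. The orbit crosses the strip if $w>0$, and leaves through the side where it entered if $w<0$.
\item[(P3)] Transits have bounded duration. During a transit with $z\in K_\pm$, the quantity $\mp\sigma w$ increases by an amount between $2c\eps$ and $C\eps$.
\end{itemize}

Indeed, $w'$ and $z'-\eps X_W$ are $O(\eps|\phi|+\eps^2)$, so (P1) follows from Lemma \ref{L:visit}; for its second assertion, cover the visit by intervals of length $\ell/2$. In (P2), a longer visit would contain, within its first $C|\log w_*|$ units of time, a point with $|w|<w_*/2$, contrary to (P1). So $w$ keeps its sign and $|w|\ge c\eps/2$. By \eqref{E:local}, $p$ cannot vanish if $w>0$, and $\phi$ cannot vanish if $w<0$. Finally, a transit stays close to the part of a frozen separatrix outside the strip. By \eqref{E:D} it changes $w$ by $-\eps(D+O(\delta)+o(1))$, where $o(1)\to0$ as $w_0,\eps\to0$. This is (P3).

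\subsection{Following an excursion}
Consider an excursion of $z^*$, of sign $\sigma$. On a neighborhood of $[s_-,s_+]$, choose a smooth function $\theta_b(s)$ with $V(\theta_b(s),z^*(s))<h$. For $\sigma=-1$ we take it near the minimum point of $V$; for $\sigma=1$ the condition is a restriction only near the ends. An orbit whose $z$-component is close to $z^*$ crosses the section $\theta=\theta_b(s)$ transversally. Near the ends of the excursion the section lies outside the strip, provided $\delta$ is small.

A \emph{step} is the interval between two consecutive crossings. It has \emph{type} $+1$ if the two crossings have the same direction, and type $-1$ otherwise. When $z\in K_\pm$ and $|w|\le w_0$, a step contains exactly one visit, and it has type $+1$ exactly when this visit crosses the strip. A step is \emph{regular} if it has type $\sigma$ and lasts less than $\ell$.

For an orbit leaving the strip near $(s_-,z_-)$, we number the steps from the next crossing on. The maximal initial sequence of regular steps is called its \emph{run}, and $\cN$ denotes the number of steps in it.

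\begin{lem}\label{L:run}
Let $(s_e,z_e)$ be close to $(s_-,z_-)$, with $W(z_e)=h$. Consider a sequence of orbits, with $\eps\to0$, which leave the strip after a visit of duration at least $\ell/2$, at points where $(s,z)\to(s_e,z_e)$.
\begin{itemize}
\item[(a)] During the run, $z$ converges uniformly to the excursion which leaves $z_e$ at time $s_e$. The slow time at which the run ends converges to the final time of this excursion, and $\eps\cN\to N(z_e)$.
\item[(b)] If the first step after the run lasts exactly $\ell$, then the following step has type $-\sigma$ and lasts less than $\ell$.
\end{itemize}
\end{lem}
\begin{proof}
Denote by $w_j$ the value of $w$ at the beginning of the visit in the $j$-th step, when there is one. The speed $\dot z$ is bounded, so we may assume that $z(s)$ converges uniformly to a path $z_\infty(s)$.

\emph{Departure.} On a short slow time interval $[s_e,s_e+s_0]$, independent of $\eps$, we have $z\in K_-$ and $|w|\le w_0$. The orbit leaves the strip with $|w|\le c\eps/5$. By (P1)--(P3) and induction, $\sigma w_1\ge c\eps$, the differences $\sigma w_{j+1}-\sigma w_j$ lie in $[c\eps,C\eps]$, and all these steps are regular. For a small constant $\bar w>0$, there are thus $O(\bar w/\eps)$ steps with $|w_j|\le\bar w$, and their total slow duration is at most
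\begin{equation}\label{E:sum}
C\eps\sum_{j\le\bar w/c\eps}|\log(cj\eps)|=O(\bar w|\log\bar w|).
\end{equation}
Since $\bar w$ is arbitrary, $z_\infty(s)\in\cD_\sigma$ for $s_e<s\le s_e+s_0$.

\emph{Middle part.} While $z$ is in a compact subset of $\cD_\sigma$, each step is $o(1)$-close to a step of the frozen pendulum, and is therefore regular. Two consecutive steps last $2T(z)+o(1)$ and displace $z$ by $2\eps[X_V]+o(\eps)$. Hence $z_\infty$ solves $\dot z=\bar X$ there, and $\eps$ times the number of steps converges to $\int ds/T$. By the uniqueness in Lemma \ref{L:leave}, $z_\infty$ coincides with the excursion up to its final time.

\emph{Arrival.} Shortly before that time, $z$ is inside $K_+$ and $0<\sigma w\le\bar w$. From then on, each regular step lowers $\sigma w_j$ by an amount in $[c\eps,C\eps]$. At most two of these steps have $|w_j|<c\eps$, and by (P2) a step with $\sigma w_j\le-c\eps$ is not regular. As in \eqref{E:sum}, the run therefore ends after $O(\bar w/\eps)$ further steps, within a slow time $O(\bar w|\log\bar w|+\eps\ell)$. Letting $\bar w\to0$ proves (a).

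In case (b), the step in question has $z\in K_+$, and its visit lasts more than $\ell/2$. It ends with $|w|\le c\eps/5$, so the next visit begins with $\sigma w\le-c\eps$. We conclude by (P2).
\end{proof}

\subsection{The topological argument}
By a \emph{family} we mean a continuous family of orbits indexed by a compact interval. A family is \emph{caught at the slow time $s$} if all its orbits have been in the strip for a duration at least $\ell/2$ at that time, and its two extreme orbits leave the strip exactly at time $s$, through opposite sides.

\begin{lem}\label{L:catch}
Suppose that each orbit of a family is in the strip at some time, depending continuously on the orbit, with $|w|\le w_0/2$. Let $s$ exceed these slow times by a fixed amount, and suppose that the flow of $X_W$ from the corresponding points stays inside $K$ until time $s$. If the extreme orbits leave through opposite sides before time $s$, then a subfamily stays in the strip until time $s$ and is caught at that time.

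If the family is caught at a time $s_1<s$, it also has a subfamily whose orbits all leave through one side, at times in $[s_1,s]$, the extreme orbits leaving at times $s_1$ and $s$.
\end{lem}
\begin{proof}
Stop each orbit when it leaves the strip, or at time $s$ if this comes first. By (P1) we have $z\in K$ and $|w|\le w_0$ until then. Exits are thus transversal, and the stopping time is continuous. The final value of $\phi$ goes continuously from $-\delta$ to $\delta$. Take a subinterval at whose ends this value is $-\delta$ and $\delta$, and inside which it is neither. All its orbits are stopped at time $s$. For the second assertion, follow the family from one extreme orbit up to the first orbit stopped at time $s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:shadow}]
We show by induction on the saddle arcs that, if $s$ belongs to a saddle arc and is not its initial time, there are families caught at time $s$ on which $\sup_{[0,s]}|z-z^*|\to0$ as $\eps\to0$.

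For the first arc, apply Lemma \ref{L:catch} to the initial conditions
$$z=z^*(0),\qquad|\phi|\le\delta,\qquad p=\operatorname{sign}(\phi)\sqrt{2(W-V)}.$$

Assume the claim for the saddle arc preceding an excursion, and let $\hat z(s)$ be this arc prolonged by the flow of $X_W$. Since the excursion is twisted, there are $s_1<s_2$, as close to $s_-$ as we wish, with $N(\hat z(s_1))\neq N(\hat z(s_2))$. Lemma \ref{L:catch} gives a family, indexed by $\xi\in[0,1]$, whose orbits leave the strip through the same side at times in $[s_1,s_2]$, the extreme ones at $s_1$ and $s_2$. By compactness of $[s_1,s_2]$, Lemma \ref{L:run} applies uniformly to this family. Reversing the parameter if necessary, we get
$$m:=\cN(1)\ge\cN(0)+2.$$

The sets $O_j=\{\xi:\cN(\xi)\ge j\}$ are open, because the section is crossed transversally. We have $1\in O_m$ and $0\notin O_{m-1}$. Let $\xi_1$ be the largest parameter outside $O_{m-1}$. By continuity, the first $m-1$ steps of the orbit $\xi_1$ have type $\sigma$ and last at most $\ell$, and one of them lasts exactly $\ell$. By Lemma \ref{L:run}(b), the first such step is followed by a step of type $-\sigma$. It must therefore be the $(m-1)$-th one. Thus the $m$-th step has type $-\sigma$ at $\xi_1$, and also for $\xi$ near $\xi_1$.

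Let $\xi_2=\inf(O_m\cap[\xi_1,1])>\xi_1$. At $\xi_2$, the $m$-th step has type $\sigma$ and lasts at most $\ell$. For $\xi\in[\xi_1,\xi_2]$ the run has $m-1$ steps, except at $\xi_1$, where it has $m-2$. By Lemma \ref{L:run}(a), the $m$-th step of each of these orbits begins with $(s,z)$ close to $(s_+,z_+)$, and with $w=o(1)$. All of them then enter the strip through the same side, at a time depending continuously on $\xi$. The orbits $\xi_1$ and $\xi_2$ leave it through opposite sides, within a duration $\ell$.

Lemma \ref{L:catch} now gives a subfamily caught at any prescribed time of the next saddle arc. Up to that time, its distance to $z^*$ is as small as we wish if $s_1,s_2$ are close to $s_-$ and $\eps$ is small. This completes the induction.
\end{proof}

\section{Drift of the Proper Actions}\label{S:drift}

We now construct chains of size $\rho\ll1$. To first approximation they follow the linear flow $\dot\zeta_j=i\nu_j\zeta_j$, and the frozen pendulum has amplitude proportional to $|R|$.

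\subsection{Chords}
Fix $I\in\R^d_{>0}$ and write $\zeta_j=\sqrt{I_j}\,e^{i\vartheta_j}$. The function $A=|R|$ is invariant under $\vartheta\mapsto\vartheta+t\one$, and we regard it as a function on the quotient torus $\T_I$. It is Lipschitz, and it is not constant, by (H3). By (H2), the flow $\dot\vartheta=\nu$ on $\T_I$ is minimal and uniquely ergodic. For $b\in\R^d$ we write $\partial_b=b\cdot\partial_\vartheta$.

A \emph{chord} of level $r>0$ is a segment of an orbit of this flow such that $A=r$ and $\dot A\ne0$ at both ends, and $A\ne r$ in between.

The pendulum $p^2/2+A\cos\phi$ has separatrix action $8\sqrt A$. For $A\neq r$, consider its orbit with action $J=8\sqrt r$, which rotates if $A<r$ and librates if $A>r$. Let $T_0(r,A)$ be the value of $T$ for this orbit, and let $\gamma(r,A)<1$ be the time average of $\cos\phi$ on it. The \emph{gain} of a chord in the direction $b$ is
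$$\int_{\text{chord}}\bigl(\gamma(r,A)-1\bigr)\,\partial_bA\,ds.$$

\begin{prop}\label{P:chord}
If $b\notin\R\one+\R\nu$, some chord in $\T_I$ has positive gain.
\end{prop}
\begin{proof}
Since $R$ has real coefficients, $A$ is even, and the symmetry $\vartheta\mapsto-\vartheta$ maps each chord to a chord with the opposite gain. So it suffices to exclude that all gains vanish. Suppose they do, and fix one orbit. Along it, $f=A^2$ is analytic and not constant, and
$$\chi=\partial_bf/\partial_\nu f$$
is meromorphic, with $\partial_bA=\chi\dot A$. We call \emph{defect} of a chord the value of $\chi$ at its right end minus its value at the left end.

We first show that all defects vanish. Suppose that a chord of level $r$ has a non-zero defect, and that $A<r$ inside it; the other case is symmetric. Call a level $r'$ critical if $r'^2$ is a critical value of $f$ on this chord. There are finitely many critical levels. Between two consecutive ones, or between the last one and $r$, the components of $\{A<r'\}$ form finitely many families of chords. In each family the defect is an analytic function of $r'$, with a Puiseux expansion at the lower end. Let $r_*$ be the lowest critical level just above which some family has a defect not identically zero. In that family, pick a chord whose level $r''$ is so close to $r_*$ that the defect keeps a strict sign on $(r_*,r'']$. Taking $A$ as the variable of integration, we find that the gain of this chord is
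$$\int_0^{r''}\bigl(\gamma(r'',r')-1\bigr)\,\bigl(\text{sum of the defects of its subchords of level }r'\bigr)\,dr'.$$
The integrand is zero for $r'<r_*$ and has a constant strict sign for $r'>r_*$. This is a contradiction.

Now let $r^2$ be a value of $f$ which is regular both on the torus and along our orbit; this excludes countably many values. Let $Z=\{f=r^2\}\subset\T_I$. The points where $\partial_\nu f\ne0$ are dense in $Z$, for otherwise $f$ would be constant on an orbit. By minimality, the points where our orbit crosses $Z$ are dense in $Z$ too. Consecutive crossings bound a chord, so $\chi$ takes the same value $\chi_r$ at all of them. Therefore the constant vector field $b-\chi_r\nu$ is tangent to the compact hypersurface $Z$, and its flow is not minimal. This means that $\chi_r=\mathbf l\cdot b/\mathbf l\cdot\nu$ for some non-zero $\mathbf l\in\Z^d$ orthogonal to $\one$.

On a time interval where $\dot f\ne0$, the continuous function $\chi$ thus takes only countably many values, and so equals a constant $\chi_0$. Put $b'=b-\chi_0\nu$. By analyticity $\partial_{b'}f$ vanishes on the whole orbit, hence on $\T_I$. So $R(\vartheta+tb')$ is a sum of exponentials $e^{it\,b'\cdot\alpha}$ whose modulus is independent of $t$. For generic $\vartheta$, its highest and lowest frequencies have non-zero coefficients. Their difference would appear as a frequency of $|R|^2$, so they coincide. By (H3), $b'\in\R\one$, contrary to the hypothesis.
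\end{proof}

\subsection{Plans}
Fix a compact set $\mathcal Q\subset\R^d_{>0}$, and put
$$A_0=\tfrac12\min_{I\in\mathcal Q}\max_{\T_I}A>0.$$
A \emph{plan} for an orbit of the linear flow consists of a time $s_*$ with $A(s_*)>A_0$, and of finitely many disjoint chords in $(0,s_*)$ outside which $A>0$ on $[0,s_*]$. Its \emph{gain} is
$$\mathcal G=\int_0^{s_*}\gamma\,\partial_bA\,ds,$$
where $\gamma=\gamma(r,A)$ on a chord of the plan of level $r$, and $\gamma=1$ elsewhere.

\begin{lem}\label{L:plan}
If $I\in\mathcal Q$ and $b\notin\R\one+\R\nu$, every orbit in $\T_I$ with $A(0)\ge A_0$ has a plan with positive gain.
\end{lem}
\begin{proof}
Take a chord with positive gain, of level $r$. Nearby orbits have nearby chords of level $r$, whose gains are at least some $c>0$. By minimality, for large $s_*$ the given orbit contains at least $c's_*$ of these chords in $(0,s_*)$, with $c'>0$, and they are disjoint.

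The function $\partial_bA$ is bounded, has mean zero, and is continuous outside a closed null set. By unique ergodicity, $\int_0^{s_*}\partial_bA\,ds=o(s_*)$. We can thus fix $s_*$ with $A(s_*)>A_0$ such that the selected chords give $\mathcal G>0$.

It remains to cover the finitely many zeros of $A$ in $[0,s_*]$. Take a small non-critical level $r_0<\min(r,A_0)$, and add those components of $\{A<r_0\}$ which are not contained in a selected chord. Their total length tends to zero with $r_0$, so the gain remains positive.
\end{proof}

\begin{lem}\label{L:realize}
Consider a plan with gain $\mathcal G>0$ in the direction $b$, for the orbit of a point $\hat z$ with $\zeta_0=0$. Suppose that $\rho$ is small, that $z\in\cC$, and that $(z/\rho,b')$ is close to $(\hat z,b)$. Then there is a chain $z^*$ on $[0,s_*]$, with $z^*(0)=z$ and $h=W(z)$, such that $|R(z^*(s_*)/\rho)|>A_0$ and the increment of $\tilde I$ along the chain satisfies
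$$|\Delta\tilde I|=O(\rho^k),\qquad b'\cdot\Delta\tilde I\le-\tfrac12\mathcal G\rho^k.$$
\end{lem}
\begin{proof}
All limits below are taken as $(\rho,z/\rho,b')\to(0,\hat z,b)$. By \eqref{E:V}, the rescaled function $\rho^{-k}(V-V_0)(\theta,\rho\,\cdot)$ converges with all its derivatives to $U=Re\{Re^{i\theta}\}$. So $\cU$ contains the relevant points where $A$ is bounded away from zero. Also $\rho^{-k/2}S\to8\sqrt A$ uniformly, and in the $C^1$ sense where $A>0$.

The vector fields $X_W$ and $\bar X$ are averages of $X_V$ over $\theta$. Since $k\ge3$, they differ from the linear vector field by $O(\rho^2)$. Hence, along any concatenation of saddle arcs and excursions, $z^*/\rho$ converges to the linear orbit of $\hat z$, together with its velocity.

For each chord of the plan, fix a short window of times beginning at its left end. For $s_e$ in this window, the linear orbit has a slightly shorter chord starting at $s_e$, of level $r_e=A(s_e)$. We follow $X_W$ until time $s_e$. There $D$ has the sign of $\dot A$, and Lemma \ref{L:leave} provides a solution of $\dot z=\bar X$. Along it, $J(h,z)$ keeps the value $S(z^*(s_e))$, and $h-W$ has the sign of $J-S$. In the librating case we have $A\ge r_e$ and $J>0$, so the solution can leave $\cD_-$ only through $\{W=h\}$. By the transversality at the ends of the chord, this solution is an excursion, and its time interval converges to the chord.

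At interior times with $A>0$, the rescaled frozen orbit converges to the orbit of $U$ with action $8\sqrt{r_e}$. By dominated convergence,
$$\rho^{-k/2}N\longrightarrow\int_{\text{chord}}\frac{ds}{T_0(r_e,A)}.$$
This limit is strictly decreasing in $s_e$. Indeed, as $s_e$ increases the chord shrinks, and for each fixed $A$ the pendulum orbit gets closer to the separatrix, so that $T_0$ increases. Therefore $N$ takes different values at the two ends of the window, and some $s_e$ in the window gives a twisted excursion. We choose such a time in each window successively. This defines the chain, and it lies in $\cC$.

By \eqref{E:V} and \eqref{E:Birkhoff},
$$\frac{d}{ds}\tilde I_j=-\rho^k\langle\partial_{\vartheta_j}U\rangle+O(\rho^{k+1}),$$
where $\langle\cdot\rangle$ is the time average on the frozen orbit during an excursion, and the value at $\theta_s$ on a saddle arc. Write $U=A\cos\phi$ with $\phi=\theta+\arg R$. The average of $\sin\phi$ on any pendulum orbit is zero. So $\langle\partial_{b'}U\rangle$ is bounded, and it converges for almost every $s$ to $\gamma\,\partial_bA$, computed for the shortened chords (pass to a subsequence along which the chosen times converge). If the windows are short enough, the integral of this limit exceeds $\frac34\mathcal G$.
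\end{proof}

\subsection{Proof of Theorem \ref{T:main}}
By Proposition \ref{P:generic} we may assume (H1)--(H3). The $\nu_j$ are distinct, so a level set of $\nu\cdot I$ in the simplex either meets the interior or is a vertex. After a small change of the points $I^l$, we may therefore assume that they lie in $\R^d_{>0}$. Decrease $\eta$ so that the closed $\eta$-neighborhood $\mathcal Q$ of the polygon $I^0\cdots I^M$ lies in $\R^d_{>0}$. Insert points in the polygon so that consecutive ones are at distance at most $\eta/4$.

Consider the compact set of pairs $(\hat z,b)$ such that $\zeta_0=0$, $I(\hat z)\in\mathcal Q$, $|R(\hat z)|\ge A_0$, and $b$ is a unit vector orthogonal to $\one$ and $\nu$. By Lemmas \ref{L:plan} and \ref{L:realize}, finitely many plans serve all pairs in a neighborhood of this set, for all small $\rho$.

Start from a point $z\in\cC$ with $I(z)=\rho^2I^0$ and $|R(z/\rho)|>A_0$. Put $h=W(z)$ and $\hat I=\tilde I/\rho^2$. We shall concatenate chains given by Lemma \ref{L:realize}. At the end of each of them, $|z|^2$ has its initial value and $V_0=W+O(\rho^k)=h+O(\rho^k)$. Consequently
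\begin{equation}\label{E:constraints}
\one\cdot\hat I=1+O(\rho),\qquad\nu\cdot\hat I=\nu\cdot I^0+O(\rho),
\end{equation}
with constants that do not depend on the number of chains used.

Suppose that the current target is $I^l$ and that $\eta/4\le|\hat I-I^l|\le\eta/2$. By \eqref{E:constraints}, the unit vector $b'=(\hat I-I^l)/|\hat I-I^l|$ is orthogonal to $\one$ and $\nu$ up to $O(\rho)$. Lemma \ref{L:realize} thus provides a chain of bounded duration which lowers $|\hat I-I^l|$ by at least $c\rho^{k-2}$, with $c>0$ independent of $\rho$, and which ends at a point where $|R(z/\rho)|>A_0$. After $O(\rho^{2-k})$ repetitions we have $|\hat I-I^l|<\eta/4$, and we pass to the next target.

We obtain a single chain, of duration $O(\rho^{2-k})$, along which $I/\rho^2$ comes successively within $\eta/2$ of each $I^l$, and along which $|z|^2=\rho^2+O(\rho^6)$. For fixed $\rho$ and small $\mu$, Theorem \ref{T:shadow} gives an orbit of $F$ which follows this chain as closely as we wish. Its horizontal angular momentum is $O(\sqrt\mu)$, so a rotation by an angle $O(\sqrt\mu)$ makes the angular momentum vertical. Since $t=s/\mu$, the theorem is proved. \qed

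\begin{rem}\label{R:time}
Consider any orbit with vertical angular momentum, $\Lambda=\Lambda^*+O(\sqrt\mu)$ and $|z|=O(\rho)$. The proof of Proposition \ref{P:nf} gives $\dot z=X_V+O(\sqrt\mu)$. By \eqref{E:V} and \eqref{E:Birkhoff}, $d\tilde I/ds=O(\rho^k)$ once $\mu$ is small. A change of the proper actions of order $\rho^2$ therefore needs a time at least $c/(\mu\rho^{k-2})$. During such a time the secular system $\dot z=X_{V_0}$ changes them by $O(\rho^3)$ only.
\end{rem}

\begin{rem}
The proof applies to the planar problem $y=0$, with $d=n$. Theorem \ref{T:main} thus gives diffusion in the plane as soon as there are three planets.
\end{rem}

\appendix
\section{Genericity of the non-degeneracy conditions}\label{A}

In this appendix we prove Proposition \ref{P:generic}. Condition (H1) holds almost everywhere, and it is empty for $n=2$. For the other two we use the variables
$$u_j=\sqrt{2/\Lambda_j}\,x_j,\qquad v_j=y_j/\sqrt{2\Lambda_j}.$$
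To first order these are $e_je^{i\varpi_j}$ and $\sin(\iota_j/2)e^{i\Omega_j}$, where $e_j$ and $\iota_j$ are the eccentricity and the inclination. The Laplace-Lagrange equations \cite[Chapter 7]{MD} read $\dot u=i\mathsf Eu$ and $\dot v=-i\mathsf Vv$, where
$$(\mathsf Eu)_j=\sum_{l\ne j}\frac{m_l}{\sqrt{a_j}}(c_{jl}u_j-c'_{jl}u_l),\qquad(\mathsf Vv)_j=\sum_{l\ne j}\frac{m_l}{\sqrt{a_j}}c_{jl}(v_j-v_l).$$
The coefficients are symmetric and analytic in the semi major axes, and $0<c'_{jl}<c_{jl}$. As $a_j/a_l\to0$,
$$c_{jl}\sim\frac34\frac{a_j^2}{a_l^3},\qquad c'_{jl}\sim\frac{15}{16}\frac{a_j^3}{a_l^4}.$$
Both matrices are self-adjoint for the norm $\sum\Lambda_j|u_j|^2$. The first is positive definite, and the second is non-negative with the constant vectors as its kernel. The $\nu_j$ are the eigenvalues of $\mathsf E$ and the non-zero eigenvalues of $-\mathsf V$. The two matrices have the same trace, whence Herman's relation $\one\cdot\nu=0$. For the two inner planets alone they are
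$$\mathsf E_0=\begin{pmatrix}X&-\varkappa X\\-\varkappa Y&Y\end{pmatrix},\qquad\mathsf V_0=\begin{pmatrix}X&-X\\-Y&Y\end{pmatrix},$$
with $X=m_2c_{12}/\sqrt{a_1}$, $Y=m_1c_{12}/\sqrt{a_2}$ and $\varkappa=c'_{12}/c_{12}\in(0,1)$.

\subsection{Condition (H2)}
We follow Herman's method of sending the outer planet to infinity \cite{Fejoz}, keeping the ratio $a_2/a_1$ fixed. We claim that, given finitely many vectors $\mathbf l\notin\R\one$, there are parameters for which $\mathbf l\cdot\nu\ne0$ for all of them and for every ordering of the frequencies. The product of $\mathbf l\cdot\nu$ over all orderings is an analytic function of the parameters, so the claim implies that (H2) holds almost everywhere.

For $n=2$, a relation $\mathbf l\cdot\nu=0$ prescribes the ratio of the eigenvalues $g_1,g_2$ of $\mathsf E_0$. But
$$\frac{g_1g_2}{(g_1+g_2)^2}=(1-\varkappa^2)\frac{XY}{(X+Y)^2},$$
which takes each value for at most two mass ratios.

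For the inductive step, let $a_n\to\infty$. Then $d-2$ frequencies tend to those of the first $n-1$ planets, and two new ones, $g$ and $g'$, tend to zero. The last diagonal entry of $\mathsf E$ is of order $a_n^{-7/2}$, and the other entries of the last row and column are $O(a_n^{-4})$. Hence $g$ is of exact order $a_n^{-7/2}$.

The frequency $-g'$ is the minimum of $\sum_{j<l}m_jm_lc_{jl}|v_j-v_l|^2$ on unit vectors orthogonal to the constants. It is at least of order $a_n^{-3}$, since $\sum\Lambda_j|v_j|^2\le\sum\Lambda_j|v_j-v_n|^2$ for such vectors. It is at most of that order, as one sees by taking $v_1=\dots=v_{n-1}$. Thus $0<g\ll|g'|$.

If the coefficients of $\mathbf l$ on the old frequencies are not all equal, the induction hypothesis gives $\mathbf l\cdot\nu\neq0$ for large $a_n$. If they are all equal, we subtract a multiple of Herman's relation and are left with a non-trivial combination of $g$ and $g'$. This does not vanish for large $a_n$, and the claim follows.

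\subsection{Two coefficients of $R$}
We show by direct calculation that $R$ contains the monomials $u_1^k$ and $v_2^2u_1^{k-2}$. Set $u_2=v_1=0$. The kinetic part of $F_{pert}$ then has only the harmonics $0,\pm1$ in $\lambda_2$. Since $q_2\ge4$, only $m_1m_2/\|Q_1-Q_2\|$ contributes to $R$. As $R$ is holomorphic, we may treat the conjugate variables as independent and set $\bar u_1=\bar v_2=0$.

Let $E$ be the eccentric longitude of the first planet, let $Z,\bar Z$ be the complex coordinates of its position, and put $\varsigma=\frac12u_1e^{-iE}$. The formulae of Keplerian motion become
$$i\lambda_1=iE+\varsigma,\qquad d\lambda_1=(1-\varsigma)\,dE,\qquad Z=a_1e^{iE}(1-\varsigma)^2,\qquad\bar Z=a_1e^{-iE},$$
and
$$\|Q_1-Q_2\|^2=\Delta-v_2^2a_2e^{-i\lambda_2}\bar Z,\qquad\Delta=(a_2e^{i\lambda_2}-Z)(a_2e^{-i\lambda_2}-\bar Z).$$
Therefore
$$\frac1{\|Q_1-Q_2\|}=\Delta^{-1/2}+\tfrac12v_2^2a_2e^{-i\lambda_2}\bar Z\,\Delta^{-3/2}+O(v_2^4).$$
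In the terms of order $0$ and $2$ in $v_2$, the coefficient of $e^{-iq_2\lambda_2}$ is a series with positive coefficients in monomials $Z^\alpha\bar Z^\beta$ with $\alpha-\beta=q_1+k'$, where $k'=k$ and $k'=k-2$ respectively. The coefficient of $e^{iq_1\lambda_1}$ in such a monomial is
$$\frac{a_1^{\alpha+\beta}}{2\pi}\int_0^{2\pi}e^{ik'E}e^{-q_1\varsigma}(1-\varsigma)^{2\alpha+1}\,dE.$$
This is $a_1^{\alpha+\beta}(u_1/2)^{k'}$ times the coefficient of $\varsigma^{k'}$ in $e^{-q_1\varsigma}(1-\varsigma)^{2\alpha+1}$. The latter has the strict sign $(-1)^{k'}$ for every $\alpha$, so there is no cancellation.

\subsection{Condition (H3)}
The polynomial $R$ involves only the first two planets, and by Lemma \ref{L:moment} it is unchanged when a constant is added to all the $v_j$. Hence
$$R=m_1m_2\bigl(R_0(u_1,u_2)+(v_1-v_2)^2R_1(u_1,u_2)+O(|v|^4)\bigr),$$
where $R_0$ and $R_1$ are non-zero and do not depend on the parameters. Let $f(u_1,u_2)$ be a linear factor of $R_0$ over $\C$, and consider the following property.
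\begin{itemize}
\item[($*$)] The eigenvalues of $\mathsf E$ and of $\mathsf V$ are simple, $f$ vanishes on no eigenvector of $\mathsf E$, and $v_1-v_2$ vanishes on no non-constant eigenvector of $\mathsf V$.
\end{itemize}

This property implies (H3). Indeed, suppose that $R$ is homogeneous for the weights $b$. Then so is $R_0$, and so is its factor $f$. As $f$ involves all $n$ eccentricity modes, these have a common weight $b_*$, and $R$ has weight $kb_*$. For each inclination mode $\zeta_l$ with $l\ge1$, the polynomial $R$ contains $\zeta_l^2$ times a monomial of degree $k-2$ in the eccentricity modes. So $b_l=b_*$ as well.

Property ($*$) says that the linear forms $f\circ\mathsf E^j$, $0\le j<n$, are independent, and likewise the forms $(v_1-v_2)\circ\mathsf V^j$, $0\le j<n-1$. It thus holds almost everywhere as soon as it holds for one value of the parameters.

Let $n=2$. A given non-zero vector $(u_1,u_2)$ is an eigenvector of $\mathsf E_0$ when
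$$X(u_1-\varkappa u_2)u_2=Y(u_2-\varkappa u_1)u_1.$$
The two sides do not vanish together, so this happens for at most one mass ratio. The form $v_1-v_2$ is a left eigenvector of $\mathsf V_0$ with eigenvalue $X+Y$. Hence ($*$) holds with at most one exception, which completes the proof for two planets.

For $n\ge3$, take $m_3=\dots=m_n=\epsilon$ small. At $\epsilon=0$ the matrices are block triangular. Their eigenvalues are those of $\mathsf E_0$ or $\mathsf V_0$, together with
$$d_j=(m_1c_{1j}+m_2c_{2j})/\sqrt{a_j},\qquad j\ge3,$$
which are small and distinct when $a_3<\dots<a_n$ are large. The eigenvectors coming from the blocks satisfy ($*$), by the case $n=2$. Normalize the eigenvectors with eigenvalue near $d_j$ by setting their $j$-th component equal to $1$. Then
$$(u_1,u_2)=\epsilon\,(\mathsf E_0-d_j)^{-1}\Bigl(\frac{c'_{1j}}{\sqrt{a_1}},\frac{c'_{2j}}{\sqrt{a_2}}\Bigr)+O(\epsilon^2),\qquad v_1-v_2=\epsilon\,\frac{c_{1j}/\sqrt{a_1}-c_{2j}/\sqrt{a_2}}{X+Y-d_j}+O(\epsilon^2).$$
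For large $a_j$, the last numerator is asymptotic to a non-zero multiple of $a_1^{3/2}-a_2^{3/2}$. The direction of $(u_1,u_2)$ tends to that of
$$\frac{a_1^{5/2}}{X}(1,\varkappa)+\frac{a_2^{5/2}}{Y}(\varkappa,1),$$
on which $f$ vanishes for at most one ratio $m_1/m_2$. We choose this ratio outside the two exceptional values, then $a_3,\dots,a_n$ large, and finally $\epsilon$ small. Property ($*$) then holds, and Proposition \ref{P:generic} is proved. \qed

\end{document}
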